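\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\bs}{\mathsf{b}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Energy loss at the first blow-up time]{Loss of energy at the first blow-up time in smoothly forced incompressible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth solution of the Euler equation, driven by a force which remains $C^\infty$ across the singular time, can lose energy at its first singularity. In every dimension $N\geq 4$ we construct such a bounded solution on the torus whose weak limit at the blow-up time $T$ retains an arbitrarily small fraction of the energy. In particular, its energy measure differs from $|u(T)|^2dx$. The example comes from a smoothly forced three-dimensional Euler flow which mixes a passive scalar in finite time. As an application we obtain anomalous dissipation for the Navier-Stokes system, $N\geq4$, with a fixed smooth initial condition and forces converging in $C^\infty$.
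\end{abstract}

\maketitle

\section{Introduction}

Let an ideal fluid fill the torus $\T^N$ and move according to the Euler equations
\begin{equation}\label{ee}
\begin{split}
u_t+u\cdot\n u+\n p&=f,\\
\n\cdot u&=0,\\
u(t=0)&=u_0.
\end{split}
\end{equation}
We take $u_0$ smooth, and $f$ smooth in space and time for all times. Then \eqref{ee} has a unique smooth solution on a maximal interval $[0,T)$. Suppose that $T<\infty$ and $u\in L^3L^3$. As $t\to T$ the velocity converges weakly in $L^2$ to a field $u(T)$, and $|u(t)|^2dx$ converges to a measure $\E_T\geq|u(T)|^2dx$. This is the energy measure introduced by Shvydkoy \cite{s}, who proposed to gauge the strength of a singularity by the failure of the identity
\begin{equation}\label{reg}
d\E_T=|u(T)|^2\,dx .
\end{equation}
Identity \eqref{reg} is equivalent to strong convergence of $u(t)$ in $L^2$, and to the validity of the energy equality at time $T$.

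Several restrictions on $\E_T$ are known for $f=0$. If $u\in L^rL^\infty$, $r\geq\frac2N+1$, then $\E_T$ does not charge sets of dimension less than $N-\frac2{r-1}$, see \cite{s}. Leslie and Shvydkoy \cite{ls} extended this to other integrability classes, and Chae and Wolf \cite{cw} excluded atoms under a Type I bound on $\n u$. These results leave open whether \eqref{reg} can fail at all. Singularities are now known to occur for $C^{1,\alpha}$ data \cite{e}, with $C^{1,\alpha}$ forces \cite{cm}, with smooth forces \cite{ab}, and for smooth data without force \cite{o1,z,abc}. No loss of energy is found in these works. For instance, the solution of \cite{abc} is bounded and converges smoothly away from one point, so it satisfies \eqref{reg}. On the other hand, Bru\`e and De Lellis \cite{bd} used the mixing flows of \cite{acm} to violate \eqref{reg} with a force that is bounded in $C^\alpha$ for all $\alpha<1$; see \cite{js,cp,li} for later developments. Forces of this regularity fall just short of the classes in which \eqref{ee} is locally well-posed.

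In Theorem~\ref{t:main} we show that \eqref{reg} fails with a $C^\infty$ force in every dimension $N\geq4$. The solution starts from a steady state, the force is as small as we wish, and all but an arbitrarily small part of the energy is lost at time $T$. The velocity stays bounded, so $\E_T$ is absolutely continuous and the loss is invisible to the concentration dimension of \cite{s}. The core of the result is the three-dimensional Theorem~\ref{t:mix}: a smoothly forced Euler flow can carry almost all the variance of a smooth scalar to infinite frequency by the time of its first singularity. The scalar then serves as the fourth velocity component, in the same way as it serves as the third in \cite{bd}. We do not obtain a loss of kinetic energy for $N=3$ or for $f=0$, and our example does not concentrate energy on a null set.

The construction rests on the fact that a strong shear responds strongly to a weak rotation. If a shear of strength $S$ is turned at the rate $g(t)/2S$, then a wave oscillating along its vortex lines has an amplitude governed by $\ddot P=gP$. For large $S$ any function $g$ can thus be imposed with a tiny force. A growing wave with a sawtooth profile creates a stronger shear on most of the volume, and the process can be repeated. This part of the argument follows known lines. The waves are those of Craik and Criminale \cite{cc}, localized as in \cite{lh,fv}. Their use in a cascade, with corrections of increasing order to keep the force smooth, goes back to C\'ordoba and Mart\'inez-Zoroa \cite{cm,cm2}; see also \cite{o1,abc}. Exactly linear inner regions, and rotation by the force as a control, appear in the work of Alp\"oge and Buckmaster \cite{ab}.

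Such a cascade by itself does not mix, since each wave moves the fluid by much less than the wavelength of the previous one. The new ingredient is a \emph{pulse}: a wave with Gaussian amplitude which appears, disappears, and leaves the velocity field exactly as it was, while the particles remain displaced. Once a pulse is gone, the next one is free to move the fluid across many of its wavelengths. Waves that grow from negligible size and decay again are also used in \cite{o2}, where viscosity removes them. Without viscosity the decay is unstable, and this is the main difficulty. We overcome it by adding a small, slowly varying flow which tunes all the harmonics of the pulse at once. At the ends of the pulse, where this tuning is not available, we switch off the rotation before the instability develops.

Section~\ref{s:loss} reduces the theorems to a single step of the cascade. The waves are constructed in Section~\ref{s:waves}, and the step is carried out in Section~\ref{s:step}. Section~\ref{s:NSE} treats the Navier-Stokes system.

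\section{Energy loss}\label{s:loss}

\begin{theorem}\label{t:main}
Let $N\geq4$, $m\in\mathbb N$ and $0<\delta<1$. There exist $T>0$, a smooth steady solution $u_0$ of the unforced Euler equations with $\|u_0\|_2=1$, and a force $f\in C_c^\infty(\T^N\times(0,\infty))$ with
\[
\|f\|_{C^m}+\int_0^\infty\|f(t)\|_2\,dt\leq\delta,
\]
such that the solution of \eqref{ee} is smooth and bounded on $[0,T)$, and
\[
\lim_{t\to T}\|u(t)\|_2\geq1,\qquad \|u(T)\|_2\leq\delta .
\]
In particular, $\E_T-|u(T)|^2dx$ has mass at least $1-\delta^2$.
\end{theorem}

\begin{theorem}\label{t:mix}
For every $\delta>0$ there exist $T>0$, $f\in C_c^\infty(\T^3\times(0,\infty))$ and a non-zero $\theta_0\in C^\infty(\T^3)$ with the following properties. The solution $v$ of \eqref{ee} on $\T^3$ with zero initial condition is smooth for $t<T$ and continuous on $\T^3\times[0,T]$. The solution of $\theta_t+v\cdot\n\theta=0$, $\theta(0)=\theta_0$, has a weak limit $\theta(T)$, and $\|\theta(T)\|_2\leq\delta\|\theta_0\|_2$.
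\end{theorem}

To deduce Theorem~\ref{t:main}, apply Theorem~\ref{t:mix} with $\delta/2$ and normalize $\theta_0$. Write $x\in\T^3$ for the first three coordinates. The field
\[
u=\big(\kappa v(x,\kappa t),\,\theta(x,\kappa t),\,0,\dots,0\big)
\]
solves \eqref{ee} with the force $\kappa^2f(x,\kappa t)$, and it has all the required properties if $\kappa>0$ is small. From now on we work in three dimensions.

\subsection{Cells}
We write $\A(v)=v_t+v\cdot\n v$, $(\n v)_{ij}=\partial_jv_i$ and $(a\otimes b)x=(b\cdot x)a$. The norm $C^k$ includes time derivatives. A linear field with a trace-free matrix $M$ is localized with the help of the identity $Mx=-\frac13\curl(x\times Mx)$.

Given a number $S\geq1$ and a function $g(t)$, let $\Omega=g/2S$, and let $e_1,e_2,e_3$ be a positively oriented orthonormal frame with $\dot e_1=\Omega e_2$, $\dot e_2=-\Omega e_1$, $\dot e_3=0$. A \emph{rotating shear} is the linear field with matrix
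\begin{equation}\label{shear}
M[S,g]=(S+\Omega)\,e_1\otimes e_2+\Omega\,e_2\otimes e_1 .
\end{equation}
Fix a smooth non-decreasing function $P_*>0$ equal to $e^{-t^2/2}$ for $t\leq-2$ and to $1$ for $t\geq-1$, and let $g_*=\ddot P_*/P_*$.

Our large parameter is $B=e^L$, where $L$ is a power of $3$. We put
\[
\ell=L^2,\qquad \e(B)=e^{-L^3},\qquad B'=e^{L^3},\qquad \ell'=L^6 .
\]
A \emph{cell of rank} $B$ is an open parallelepiped $Q(t)$, $-\ell\leq t\leq1$, centered at the origin and carried by a field $v=M[S,g_*]x$, where $1\leq S\leq B$ and
\[
\{|x|<1/B\}\subset Q(-\ell)\subset\{|x|<B\}.
\]
A smooth function $\theta$ is called \emph{$\e$-mixed} on a set, with \emph{remainder} $r$, if on this set
\begin{equation}\label{mixed}
\theta=\dv G+r,\qquad |G|\leq\e^{3.3},\qquad|\n\theta|\leq\e^{-3.7},
\end{equation}
with $G$ and $r$ smooth up to the boundary. One step of the cascade is the following statement.

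\begin{lemma}\label{l:step}
For each $k\geq1$ there is $B(k)$ such that the following holds. Let $Q$ be a cell of rank $B\geq B(k)$ with velocity $v$. Let $|\theta|\leq1$, and let $\theta$ be $\e(B)$-mixed on $Q(-\ell)$ with remainder $r$. Then there are numbers $\tau\geq e^{-L^2}$ and $t_0$, depending only on $B$ and $k$, with $[t_0-\tau\ell',t_0+\tau]\subset(0,1)$, and there are smooth $v'$, $p$, $f$, defined for $-\ell\leq t\leq t_0+\tau$, such that:
\begin{itemize}
\item[(a)] $v'-v$, $p$ and $f$ are compactly supported in $Q(t)$ and vanish for $t$ near $-\ell$. Moreover, $\dv v'=0$ and
\[
\A(v')-\A(v)+\n p=f,\qquad \|f\|_{C^k}+\|v'-v\|_\infty\leq B^{-k}.
\]
\item[(b)] $Q$ contains finitely many disjoint parallelepipeds $Q'$, of total volume at least $(1-B^{-1/2})|Q|$, which are cells of rank $B'$ for the field $v'$ when time is measured by $(t-t_0)/\tau$ and the origin moves with the center of $Q'$. The paths of the centers have $C^k$ norm at most $B'$.
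\item[(c)] At time $t_0-\tau\ell'$ the scalar $\theta$ transported by $v'$ is $\e(B')$-mixed on each $Q'$, with a remainder $r'$ satisfying
\[
\|r'\|_{L^2(\bigcup Q')}\leq\|r\|_{L^2(Q)}+B^{-1}|Q|^{1/2}.
\]
\end{itemize}
\end{lemma}

\subsection{Proof of Theorem~\ref{t:mix}}
Take $B_0$ large, and let $B_{j+1}=B_j'$. Choose integers $k_j\to\infty$ with $B_j\geq B(k_j)$. Let $Q_0$ be a cell of rank $B_0$ with $S=1$ which is initially the unit cube. Cutting off its velocity away from the cell, in space and in time, we obtain a smooth compactly supported divergence-free field $v^0$. It solves \eqref{ee} with the force $\A(v^0)$. At the initial time of $Q_0$ let
\[
\theta=\chi(x)\cos\big(\e(B_0)^{-3.5}x_1\big),
\]
where $\chi$ is a fixed non-zero cutoff supported in the cube. Then $\|\theta\|_2\geq c>0$, and $\theta$ is $\e(B_0)$-mixed with a remainder bounded by $1/B_0$.

Apply Lemma~\ref{l:step} to $Q_0$, then to all the resulting cells, and so on, with $k=k_j$ in generation $j$. This is legitimate since $\A(v')-\A(v)$ is unaffected by time-dependent translations. Let $v^j$ be the velocity after $j$ steps. The time intervals of the generations are nested, and their left endpoints $T_j$ increase strictly to a time $T$. Each compact subinterval of $(-\infty,T)$ is affected by finitely many steps, so the limit $v$ and its pressure are smooth for $t<T$.

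The unit of time in generation $j$ lies between $1/B_j$ and $1$. For fixed $m$ and large $j$, property (b) bounds the centers of the cells of this generation by $B_j^{C_m}$ in $C^m$. So, in the original variables, the force added in generation $j$ is at most $B_j^{C_m-k_j}$ in $C^m$, and the added velocity is at most $B_j^{1-k_j}$. Hence $v$ is continuous up to time $T$, and the total force is smooth up to time $T$. We extend it to a smooth compactly supported force by Borel's lemma.

Since $v$ is bounded, $\theta(t)$ has a weak limit $\theta(T)$. The scalar remains supported in $Q_0(t)$, and the part of $Q_0$ outside the cells of generation $j$ has volume at most $\sum_iB_i^{-1/2}$. By (c), the remainders in generation $j$ have $L^2$ norm at most $2\sum_iB_i^{-1}$. For a smooth $\varphi$ and a cell $Q$ of generation $j$, at time $T_j$,
\[
\Big|\int_Q\varphi\dv G\Big|\leq CB_j\,\e(B_j)^{3.3}\,|Q|\,\|\varphi\|_{C^1}.
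\]
Summing over the cells and letting $j\to\infty$ we find
\begin{equation}\label{final}
\|\theta(T)\|_2\leq2\sum_iB_i^{-1}+\Big(\sum_iB_i^{-1/2}\Big)^{1/2},
\end{equation}
and the right hand side is less than $\delta\|\theta\|_2$ if $B_0$ is large. It remains to place the flow in a large torus, rescale, and start the clock before the force is turned on. \qed

\section{Waves on a rotating shear}\label{s:waves}

Let $\Gamma\geq2$ be a large parameter. We write $F\preceq h$ if
\[
|\partial^\alpha F|\leq\Gamma^{C_\alpha}h
\]
pointwise for every derivative in all the variables. The weight $h>0$ need not be smooth. We call $F$ \emph{tame} if $F\preceq1$, and we write $O(h)$ for a term which is $\preceq h$. The exponents, and all constants denoted by $C$, may depend on the fixed integers $k,n,J$ below, but on no other parameter. Cutoffs on scales at least $\Gamma^{-C}$ are tame. If $v$ is tame and $V\preceq h\leq1$, then $\A(v+V)-\A(v)\preceq h$. Thus small tame perturbations cost a small force.

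\subsection{Expansions}\label{s:exp}
Let $v$ be divergence-free and tame along an open family of its trajectories, on a time interval of length at most $\Gamma$. Suppose that its flow $X$ satisfies $|\n X|\leq\Gamma^C$ there. By the variational equations, $X$ and $X^{-1}$ are then tame. Let $M=\n v$ and $D_t=\partial_t+v\cdot\n$. Let $\phi$ be a transported function which initially is affine with unit gradient, and let $\xi=\n\phi$, so that $D_t\xi=-M^T\xi$. The \emph{amplitude equation} is
\begin{equation}\label{amp}
D_tb=-Mb+2\,\frac{\xi\cdot Mb}{|\xi|^2}\,\xi,\qquad b\cdot\xi=0 .
\end{equation}

Fix integers $k\geq1$ and $n\geq3$, and let $J=n(k+3)$. Let $U=\sum_{j=1}^J\e^jU_j$, where the $U_j(x,t)$ are tame, divergence-free and orthogonal to $\xi$. We look for a velocity and an additional pressure of the form
\[
v+U+\e^2W(x,t,\e^{-n}\phi),\qquad \e^{n+2}\,\Pi(x,t,\e^{-n}\phi).
\]
Here $W=\sum_{j\geq0}\e^jW_j$ and $\Pi=\sum_{j\geq0}\e^j\Pi_j$ are formal series, $2\pi$-periodic with zero mean in the last variable $s$. We denote the mean by $\langle\cdot\rangle$ and the zero-mean primitive by $\partial_s^{-1}$. Incompressibility and the oscillating part of the momentum equation read
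\begin{align}
\xi\cdot W&=-\e^n\partial_s^{-1}\dv W,\label{w1}\\
D_tW+MW+\xi\,\partial_s\Pi&=-\e^n\n\Pi-U\cdot\n W-W\cdot\n U-\e^2\big(\cN-\langle\cN\rangle\big),\label{w2}
\end{align}
where $\n$ acts at fixed $s$, and
\[
\cN=W\cdot\n W-(\partial_s^{-1}\dv W)\,\partial_sW .
\]

These equations are solved recursively. Equation \eqref{w1} gives the component of $W_j$ along $\xi$. The component of \eqref{w2} along $\xi$ gives $\Pi_j$. What remains is \eqref{amp} for the part of $W_j$ orthogonal to $\xi$, with a source made of earlier coefficients. We prescribe a solution $W_0$ of \eqref{amp}, and take zero initial values for $j\geq1$.

The recursion is \emph{local}: the coefficients near a point depend only on $v$, $U$ and $W_0$ near the past trajectory of this point. In particular they vanish where $W_0$ vanishes identically. If near this trajectory $v$ is affine, $U=0$, and $W_0$ does not depend on $x$, then $W_j=0$ for all $j\geq1$.

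\begin{lemma}\label{l:prop}
Let $0<h\leq1$ be a weight on a piece $t_1\leq t\leq t_2$ of a trajectory. Suppose that all solutions of \eqref{amp} satisfy
\begin{equation}\label{green}
|b(t)|\leq\Gamma^C\,\frac{h(t)}{h(t')}\,|b(t')|,\qquad t_1\leq t'\leq t\leq t_2 .
\end{equation}
\begin{itemize}
\item[(a)] If $W_j\preceq h$ at $t_1$ for all $j\leq J$, then $W_j,\Pi_j\preceq h$ on $[t_1,t_2]$.
\item[(b)] If $t_1$ is the initial time, $U=0$, $W_0$ is tame and $\n W_0,\Pi_0\preceq h$, then $W_j,\Pi_j\preceq h$ for $1\leq j\leq J$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Lagrangian coordinates, and induction first on $j$ and then on the order of the derivative. The source for $W_j$ is a sum of linear and quadratic expressions in the earlier coefficients, so it is $\preceq h$. In case (b) we use that each of its terms contains a gradient of an earlier coefficient. For a derivative of $W_j$ in the labels or in $s$, the component along $\xi$ is given by \eqref{w1}. The orthogonal part solves \eqref{amp} with a source that also contains lower derivatives of $W_j$. Duhamel's formula and \eqref{green} give the bound. Time derivatives and $\Pi_j$ are read off the equations.
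\end{proof}

To truncate the series we write it as a curl. Define $Y=\sum\e^jY_j$ recursively by
\[
Y=-|\xi|^{-2}\,\partial_s^{-1}\,\xi\times(W-\e^n\curl Y).
\]
The series $W-\xi\times\partial_sY-\e^n\curl Y$ is parallel to $\xi$ and satisfies \eqref{w1}. Its first non-zero coefficient would be orthogonal to $\xi$, so the series vanishes. For a tame cutoff $\kappa(x,t)$ put
\begin{equation}\label{trunc}
w=\curl\Big(\e^{n+2}\kappa\sum_{j\leq J}\e^jY_j(x,t,\e^{-n}\phi)\Big),\qquad
p=\e^{n+2}\kappa\sum_{j\leq J}\e^j\Pi_j(x,t,\e^{-n}\phi).
\end{equation}
Where $\kappa$ depends only on $t$, the field $w$ equals $\e^2\kappa\sum_{j\leq J}\e^jW_j$ plus the terms $\e^{j+n+2}\kappa\curl Y_j$ with $J-n<j\leq J$.

\begin{lemma}\label{l:trunc}
Suppose that $W_0,\dots,W_J$ are tame on the support of $\kappa$, and $\preceq\e^J$ on the support of $\n_{x,t}\kappa$. Suppose also that $\kappa\in\{0,1\}$ off the latter set. Then
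\[
\A(v+U+w)-\A(v)+\n p=D_tU+MU+U\cdot\n U+\e^4\kappa\langle\cN\rangle+f_*,
\]
where the series $\langle\cN\rangle$ is truncated at order $J-2$, and $\|f_*\|_{C^k}\leq\Gamma^C\e^n$. In particular, the right hand side is at most $\Gamma^C\e$ in $C^k$.
\end{lemma}

\begin{proof}
Equations \eqref{w1} and \eqref{w2} hold up to order $\e^J$. Every term they leave over, and every term present on the support of $\n_{x,t}\kappa$, is $O(\e^{J-n})$ as a function of $(x,t,s)$. Substituting $s=\e^{-n}\phi$ costs a factor $\Gamma^C\e^{-nk}$ in $C^k$. The other terms on the right do not oscillate.
\end{proof}

\subsection{The rotating shear}\label{s:rot}
Let $v=M[S,g]x$ with $S\leq\Gamma$, and let subscripts denote components in the moving frame. The particles obey $\dot x_1=(S+g/S)x_2$ and $\dot x_2=\dot x_3=0$. So
\[
a=(x_1-\sigma x_2,\;x_2,\;x_3),\qquad \sigma(t)=\int_0^t(S+g/S)\,dt',
\]
are Lagrangian coordinates. We call them \emph{labels}. Take $\phi=x_3$, and call a vector \emph{planar} if it is orthogonal to $e_3$. The amplitude equation is then $\dot b=-Mb$ for planar $b$, that is,
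\[
\dot b_1=-Sb_2,\qquad \dot b_2=-g\,b_1/S .
\]
If $\ddot P=gP$ and $P>0$, it has the solution
\[
\bs=-SP\,e_1+\dot P\,e_2 .
\]
In label coordinates the vector $\bs$ is equal to $\dot\eta$, where
\begin{equation}\label{eta}
\eta=(\dot P/S-\sigma P,\;P,\;0).
\end{equation}
For a planar solution of $D_tc+Mc=F$ put $\rho=\bs\wedge c=\bs_1c_2-\bs_2c_1$. Then
\begin{equation}\label{rho}
D_t\rho=\bs\wedge F,\qquad D_t(c_1/P)=\rho/P^2+F_1/P .
\end{equation}
If $|\dot P|\leq\Gamma P$, it follows that \eqref{green} holds with $h=P$ on any interval where $P(t')\leq CP(t)$ for $t'\leq t$.

\subsection{Pulses}\label{s:pulse}
Now let $P=e^{-t^2/2}$ and $g=t^2-1$ on $|t|\leq\ell$, where $4\leq\ell\leq\Gamma$, and let $n=10$. Let $0<A\leq1$ be a function of $(a_1,a_2)$ such that $\log A$ is tame. We start the recursion at $t=-\ell$ with
\[
W_0=A\,\bs\cos s .
\]
For $t>0$ the estimate \eqref{green} with $h=P$ fails, and in general the corrections grow like $1/P$. The field $U$ will be used to prevent this. Fix an odd function $\beta\in C_c^\infty(-1,1)$ with $\int\beta\dot P\,dt=2$.

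\begin{lemma}\label{l:tune}
There are planar fields $U_j=(-\partial_{x_2}\psi_j,\partial_{x_1}\psi_j)$, $1\leq j\leq J$, with $U_1=S\beta(t)x_2e_1$, such that $\psi_j$ is independent of $x_3$ and supported in $|t|<1$, and
\[
\psi_j\preceq1,\qquad W_j\preceq AP\qquad\text{for } j\leq J,\quad|t|\leq\ell,\quad|a|\leq\Gamma .
\]
\end{lemma}

\begin{proof}
We work on the whole plane, and allow all bounds to grow polynomially in $|a|$.

Put $\zeta=\frac12\e^2Ae^{is}$. Then $D_t\zeta=0$, $\n\zeta=\zeta\n\log A$ and $\zeta\bar\zeta=\frac14\e^4A^2$. Since $\n\log A$ and $A^2$ are tame, the recursion produces a series of the form
\[
\e^2W=\sum_{q\geq0}\sum_{m\geq1}\e^q\zeta^mc^q_m(a_1,a_2,t)+\text{complex conjugate}.
\]
The coefficient $c^q_m$ belongs to $W_j$ with $j=q+2(m-1)$. We call $q$ its \emph{level}, and we consider only $j\leq J$. A product of $\zeta$ with $\bar\zeta$ raises the level by $4$, and the terms with $\e^n$ in \eqref{w1} and \eqref{w2} raise it by $10$.

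Nothing depends on $x_3$, and $W_0$ is even in $s$. Hence the planar part of $W$ and the pressure $\Pi$ are even in $s$, and $W\cdot e_3$ is odd. So the planar parts of the $c_m^q$ are \emph{real}. The third components and the pressure are expressed through them, and from now on $c^q_m$ denotes the planar part.

Each $c=c^q_m$ solves an equation $D_tc+Mc=F$. The source is made of coefficients of lower level, coefficients of the same level with smaller $m$, and the fields $U_1,\dots,U_q$. Suppose that these coefficients are $\preceq P$ and these fields are tame. Then $F\preceq P$, and $\rho^q_m=\bs\wedge c^q_m$ satisfies $D_t\rho_m^q\preceq P^2$. It vanishes at $t=-\ell$. If also
\begin{equation}\label{obstr}
\rho^q_m(\cdot,\ell)=0,
\end{equation}
then integration from the nearer endpoint gives $\rho^q_m\preceq P^2$, and \eqref{rho} gives $c^q_m\preceq P$. It therefore suffices to achieve \eqref{obstr}.

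Let $w^q=\sum_m\zeta^mc^q_m$, a formal power series in $\zeta$. On such series consider the derivation
\[
\D=D_t+w^0\cdot\n-(\partial_s^{-1}\dv w^0)\,\partial_s .
\]
At level zero, \eqref{w2} reads $\D w^0+Mw^0=0$. Hence $\D(\bs\wedge w^0)=0$. This proves \eqref{obstr} for $q=0$, and shows that
\[
w^0=\alpha\,\bs,\qquad \D\alpha=0,\qquad\alpha=\zeta+(\text{higher powers of }\zeta).
\]
By \eqref{eta} the series $z=a-\alpha\eta(t)$ also satisfies $\D z=0$. At level $q\geq1$ we have
\[
\D w^q+Mw^q+\big((w^q+U_q)\cdot\n-(\partial_s^{-1}\dv w^q)\partial_s\big)w^0+w^0\cdot\n U_q=F^q,
\]
where $F^q$ is determined by the lower levels, and $F^1=0$. The third term is parallel to $\bs$. Since $\bs\wedge U_q=\bs\cdot\n\psi_q$, we obtain
\[
\D(\bs\wedge w^q)=\alpha H+\bs\wedge F^q,\qquad H=-(\bs\cdot\n)^2\psi_q .
\]
Regard $H$ as a function of the labels and of time. Since $\D\alpha=\D z=0$, the contribution of $U_q$ to $\bs\wedge w^q$ at times $t\geq1$ is the Taylor expansion of
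\begin{equation}\label{control}
\alpha\int_{-1}^1H\big(z+\alpha\eta(t'),t'\big)\,dt' .
\end{equation}
For $q=1$ we have $H=S\beta\dot P^2$, which is odd in $t$ and independent of $a$. So \eqref{obstr} holds for $q=1$ and all $m$.

Let $q\geq2$. Any real tame $H$ supported in $|t|<1$ can be realized, by integrating twice along the direction $\bs(t)$ from the line $x_1=0$. By \eqref{eta},
\[
\eta=P\cdot\big(-St-t^3/3S,\;1,\;0\big).
\]
The functions $t^lP^r$ are linearly independent on $(-1,1)$. So for each $m\geq1$ there is a fixed $\beta_m\in C_c^\infty(-1,1)$ such that
\[
\int\beta_m\,t^lP^r\,dt=(m-1)!\,\delta_{l,0}\,\delta_{r,m-1},\qquad 0\leq r\leq m-1,\quad0\leq l\leq3m .
\]
For $H=\beta_m(t)\,y(a_1,a_2)$ the series \eqref{control} equals
\[
\zeta^m\,\partial_{a_2}^{m-1}y+(\text{higher powers of }\zeta).
\]
We start with $U_q=0$ and add such terms for $m=1,2,\dots$ in turn. At the $m$-th step the current value of $\rho^q_m(\cdot,\ell)$ is real and tame, and we solve $\partial_{a_2}^{m-1}y=-\rho_m^q(\cdot,\ell)$ by integration from $a_2=0$. This achieves \eqref{obstr} for $m$ and preserves it for all smaller $m$.
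\end{proof}

The field $U_1$ was put in to make the pulse displace the particles. Suppose that $P(\ell-2)\leq\e^J$, and that $\e\leq\Gamma^{-C}$ with $C$ large. Define $w$ by \eqref{trunc}, with a cutoff $\kappa(t)$ equal to $1$ for $|t|\leq\ell-2$ and to $0$ for $|t|\geq\ell-1$. In label coordinates, let $Z_t$ be the flow of $v+U$ starting at time $-\ell$, and let $Z_t\circ\Psi_t$ be the flow of $v+U+w$. Put $\Psi=\Psi_\ell$.

\begin{lemma}\label{l:net}
There is a constant vector $\Xi$ with $1\leq|\Xi|\leq\Gamma^C$ such that, whenever $|a|\leq\Gamma/2$ and $A=1$ on the $\e^{1/2}$-neighborhood of $a$,
\[
\big|\Psi^{-1}(a)-a+\e^3\,\Xi\cos(\e^{-10}a_3)\big|\leq\Gamma^C\e^4,\qquad|\n\Psi^{-1}(a)|\leq\Gamma^C\e^{-7}.
\]
\end{lemma}

\begin{proof}
Where $A=1$ we have $W_1=c(t)\cos s$, with $\dot c+Mc=-S\beta\dot Pe_1$. In particular, $\dot c_1=-S(c_2+\beta\dot P)$. Since $c\preceq P$, it follows that $|\int\kappa c_2\,dt+2|\leq\Gamma^C\e^J$.

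Next,
\[
Z_t(a)=a+\e\Big(Sa_2\int_{-\ell}^t\beta,\;0,\;0\Big)+O(\e^2),
\]
and $Z_t$ preserves $a_3$. The map $\Psi_t$ is the flow of the pull-back of $w$ by $Z_t$. Recall that $W_j\cdot e_3=0$ for $j<10$. So in the variables $a'=(a_1,a_2)$ and $s=\e^{-10}a_3$ this flow solves
\[
\dot a'=\e^2\kappa\,\big(\dot\eta+\e\,\tilde c(t)\big)\cos s+O(\e^4),\qquad \dot s=O(\e^2),
\]
where $\tilde c$ is tame and $\tilde c_2=c_2$. We have $|\int\kappa\dot\eta\,dt|\leq\Gamma^C\e^J$. With $\Xi=\int\kappa\tilde c\,dt$ we conclude that
\[
\Psi^{\pm1}(a',s)=\big(a'\pm\e^3\,\Xi\cos s+O(\e^4),\;s+O(\e^2)\big).
\]
Returning to the variable $a_3$ gives both bounds.
\end{proof}

\section{Proof of Lemma~\ref{l:step}}\label{s:step}

Fix $k$ and put
\[
\lambda=e^{L^2},\qquad\mu=\lambda^{-2/n_1},\qquad\tau=\lambda^{-2/n_2},\qquad n_2=8(k+3).
\]
We use the expansions of Section~\ref{s:exp} three times, with $\Gamma=B$, $\Gamma=1/\mu$ and $\Gamma=\lambda$. The constants in the second application depend only on $k$. We choose $n_1$ large, and then $B$ large, so that
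\begin{equation}\label{hier}
B^C\leq\mu^{-1},\qquad \mu^{-C}\leq\tau^{-1},\qquad\lambda^C\leq\e(B)^{-1}=B'
\end{equation}
for the constants $C$ arising in the three applications, respectively. For a parallelepiped $K$, we denote by $K^{(j)}$ its concentric copy dilated by the factor $1-j/B$.

\subsection{A stronger shear}\label{s:one}
Let $\Gamma=B$, $n=n_1$, $\e^2=\mu$ and $U=0$, so that $\e^{-n}=\lambda$. Let $\Theta(s)$ be a tame periodic function with zero mean such that $\Theta'=1$ outside one interval of length $1/B$ in each period. The slabs where $\Theta'(\lambda x_3)=1$ in this sense will be called \emph{teeth}. Let $\chi(a)$ be a cutoff compactly supported in $Q$ and equal to $1$ on $Q^{(1)}$. In Section~\ref{s:rot} take $P=P_*$, and let
\[
W_0=-\chi\,\bs\,\Theta(s).
\]
By Lemma~\ref{l:prop}, $W_j\preceq P_*$. Let $\kappa(t)$ vanish for $t\leq-\ell+1$ and equal $1$ for $t\geq-\ell+2$. Since $P_*(2-\ell)\leq\e^J$, Lemma~\ref{l:trunc} applies. We obtain a field $v_1$ at the cost of a force of size $B^C\mu^{1/2}$ in $C^k$.

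By locality, $v_1=v-\mu\kappa\bs\,\Theta(\lambda x_3)$ on $Q^{(1)}$. In particular,
\begin{equation}\label{v1}
v_1=S\big(x_2+\mu\Theta(\lambda x_3)\big)e_1\qquad\text{on }Q^{(1)}\text{ for }t\geq-1,
\end{equation}
and the frame no longer turns. The labels of the particles change by at most $B^C\mu$. On the part of each tooth lying in $Q^{(2)}$, the flow from time $-\ell$ to time $0$ is affine, with a matrix bounded by $\lambda$.

\subsection{Rotation of the new shear}\label{s:two}
From now on we measure time in units of $\tau$, which multiplies velocities by $\tau$. Returning to the old unit increases the $C^k$ norm of a force by a factor at most $\tau^{-k-2}$. In this subsection $\Gamma=1/\mu$, $n=n_2$ and $\e^2=\tau$, so again $\e^{-n}=\lambda$.

Put
\[
S_0=\tau S,\qquad S'=S_0\sqrt{1+\mu^2\lambda^2},\qquad\delta=S_0/S',\qquad\gamma=\sqrt{1-\delta^2}.
\]
Then $\lambda^{3/4}\leq S'\leq\lambda$ and $(S')^{-2}\leq\delta\leq1/S'\leq\tau$. On the teeth the gradient of \eqref{v1} is $S'e_1'\otimes e_2'$, where
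\[
e_1'=e_1,\qquad e_2'=\delta e_2+\gamma e_3,\qquad e_3'=\delta e_3-\gamma e_2 .
\]
Let $I=6\log_3L$, $t_i=4i\ell'$ and $T'=t_{I+1}+1$. Choose a function $g'$ on $[0,T']$, tame with respect to $B$, which vanishes near $0$ and satisfies
\[
g'(t)=\begin{cases}(t-t_i)^2-1,&|t-t_i|\leq\ell',\quad1\leq i\leq I,\\ g_*(t-t_{I+1}),&t\geq t_{I+1}-\ell'.\end{cases}
\]
Our aim is to turn the gradient on the teeth into $M'=M[S',g']$. Its frame $e_i'(t)$ starts from the one above, and $\Omega=g'/2S'$.

We first find the mean flow which does this. Let
\[
\xi=\gamma e_2'(t)+\delta e_3',\qquad\nu=\delta e_2'(t)-\gamma e_3' .
\]
Then $\xi(0)=e_3$, $\nu(0)=e_2$, and $\xi\cdot x$ is transported by the field $M'x$. The corresponding amplitude equation has the solution $c=c_1e_1'(t)+c_*\nu$, where
\[
\dot c_1=-S_0c_*,\qquad\dot c_*=-\delta g'c_1/S',\qquad c_1(0)=1,\quad c_*(0)=0 .
\]
Thus $\ddot c_1=\delta^2g'c_1$, which gives $c_1-1\preceq\delta^2$ and $c_*\preceq\delta/S'$. Set
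\[
\bar M=M'-\gamma S'c\otimes\xi .
\]
Since $c\cdot\xi=0$, this matrix is trace-free, $\bar Mc=M'c$, and $\bar M^T\xi=M'^T\xi$. So $\xi$ and $c$ solve the same equations for the field $\bar Mx$. Using $e_2'-\gamma\xi=\delta\nu$ and $e_i'(t)-e_i'(0)\preceq1/S'$ we find
\[
\bar M=S_0\,e_1\otimes e_2+\Omega E+R_0,\qquad R_0\preceq\delta .
\]
Here $E=e_1'\otimes e_2'+e_2'\otimes e_1'$, and in this and the following formulas the frame $e_i'$ is frozen at $t=0$.

We will switch the rotation off at a time depending on $y=x\cdot e_3'$. Let $t^*(y)$ be a tame $\mu^2$-periodic function with values in $[0,T'+1]$, which vanishes on $\mu^2\mathbb Z$ and equals $T'+1$ at distance at least $\mu^2/B$ from this set. Let $\chi_1(y,t)$ be a cutoff equal to $1$ for $t\leq t^*+\mu$ and to $0$ for $t\geq t^*+2\mu$. Let $\chi(x)$ be supported in $Q^{(2)}(0)$ and equal to $1$ on $Q^{(3)}(0)$. Define
\[
V=\curl\Big(\chi\chi_1\Big[\frac\Omega2\big((x\cdot e_2')^2-(x\cdot e_1')^2\big)e_3'-\frac13\,x\times R_0x\Big]\Big),\qquad\bar v=S_0x_2e_1+V .
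\]
Then $V\preceq1/S'$, and $\bar v=\bar Mx$ where $\chi\chi_1=1$. Since $\n\chi_1$ is parallel to $e_3'$, we also have
\begin{equation}\label{V}
V=\chi_1\Omega Ex+O(\delta)\qquad\text{where }\chi=1 .
\end{equation}

We run the recursion on the background $\bar v$ for $0\leq t\leq T'$, with initial phase $x_3$, $U=0$, and
\[
W_0=S\mu\,c(x,t)\,\Theta(s),\qquad c(x,0)=e_1 .
\]
As $T'|\n\bar v|\leq1$, condition \eqref{green} holds with a constant weight. For $V=0$ we would have $c=e_1$ and $\xi=e_3$, so Gronwall's inequality gives $c-e_1,\ \xi-e_3,\ \Pi_0\preceq1/S'$. By Lemma~\ref{l:prop}(b), the field \eqref{trunc} with $\kappa=1$ has the form
\begin{equation}\label{w2nd}
w=\tau\,\widetilde W(x,t,\lambda\phi),\qquad\widetilde W=W_0+O(\tau^{1/2}/S').
\end{equation}

Let $v_2=\bar v+w$. The particles of $\bar v$ and of $v_2$ move by at most $\tau\Gamma^C$, which is negligible on the scales of $\chi$ and $\chi_1$. By locality, $v_2=v_1$ for small $t$ and outside a small neighborhood of the support of $\chi$. So $v_2$ extends by $v_1$ to the whole cell. The field \eqref{v1} is a steady solution, while $\A(\bar v)$ and $\langle\cN\rangle$ are $\preceq1/S'$. By Lemma~\ref{l:trunc}, the additional force in the old unit of time is at most $\tau^{-k-2}\Gamma^C/S'\leq\lambda^{-1/2}$ in $C^k$.

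At $t=0$ divide space into boxes with sides $\mu/\lambda$, $\mu/\lambda$, $\mu^2$ along $e_1',e_2',e_3'$, whose ends lie on the planes $y\in\mu^2\mathbb Z$. On each box $\lambda x_3$ varies by at most $2\mu$. We keep the boxes $K$ whose closures lie in the interior of a tooth and in $Q^{(4)}(0)$. They fill all but a fraction $C/B$ of $Q$.

To a particle of $v_2$ starting in $K$ we assign the initial value of $t^*$, and call it its \emph{stopping time}. Up to that time, locality gives
\[
v_2=\bar Mx+S_0\mu\,c(t)\,\Theta(\lambda\xi\cdot x)
\]
near the particle. So the particle stays in its tooth, and near it $v_2$ is affine with matrix $M'$. After the stopping time we need only the absence of strong amplification.

\begin{lemma}\label{l:edge}
Let $\xi'$ be the gradient of a phase transported by $v_2$, equal to $e_3'$ up to the stopping time. Along a particle starting in $K$, every solution of $\dot b=(\n v_2)b$, and every solution of the amplitude equation for $v_2$ and $\xi'$, satisfies
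\[
|b(t)|\leq\lambda^2|b(t')|,\qquad t^*\leq t'\leq t\leq T'.
\]
\end{lemma}

\begin{proof}
Let $M=\n v_2$, and let the dot denote the derivative along the particle. Since $\tau\lambda S\mu=\gamma S'$, it follows from \eqref{w2nd} and \eqref{hier} that
\[
M=S'c\otimes\tilde\xi+R,\qquad\tilde\xi=\gamma\Theta'\xi,\qquad|\tilde\xi|\leq B^C,\qquad|R|\leq\mu .
\]
As $c\cdot\xi=0$, we have $Mc=(\n\bar v)c+O(\tau/S')$. Also $\dot c$ differs from $(\partial_t+\bar v\cdot\n)c$ by $w\cdot\n c=O(\tau/S')$, and by \eqref{amp} the latter derivative is bounded by $|(\n\bar v)c|$. Finally, \eqref{V} and $e_1\cdot\n\chi_1=0$ give
\[
(\n\bar v)c=\chi_1\Omega e_2'+O(\delta).
\]
The function $\chi_1$ vanishes along the particle after time $t^*+3\mu$. Therefore $\omega=S'(|Mc|+|\dot c|)$ satisfies
\[
\omega\leq C\chi_1|g'|+\tau\Gamma^C,\qquad\int_{t^*}^{T'}\omega\,dt\leq B^C\mu .
\]

Let $m=S'c\cdot\xi'$. At the stopping time $|m|\leq S'|c_*|\leq\mu$. From $\dot\xi'=-M^T\xi'$ we get
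\[
|\dot m|\leq\omega|\xi'|,\qquad|\dot\xi'|\leq B^C|m|+\mu|\xi'| .
\]
Since $T'\leq B$, it follows that $|m|\leq B^C\mu$ and $\frac12\leq|\xi'|\leq2$ on $[t^*,T']$.

Now write $b=S'b_1c+b_2$, where the scalar $b_1$ is defined by $\dot b_1=\pm\tilde\xi\cdot b$ and $b_1(t')=0$. The sign is that of the term $Mb$ in the equation for $b$. We have $\tilde\xi\cdot b=\tilde\xi\cdot b_2$ and
\[
Mb=S'b_1Mc+S'(\tilde\xi\cdot b_2)c+Rb_2 .
\]
The middle term cancels in the equation for $b_2$, except in $\xi'\cdot Mb$, where it contributes $m\,\tilde\xi\cdot b_2$. Hence, for either equation,
\[
|\dot b_1|\leq B^C|b_2|,\qquad|\dot b_2|\leq C\omega|b_1|+B^C\mu|b_2| .
\]
By \eqref{hier} this gives $|b_2|\leq2|b(t')|$ and $|b_1|\leq B^C|b(t')|$.
\end{proof}

\subsection{Insertion of the pulses}\label{s:three}
From now on $\Gamma=\lambda$. The field $v_2$ is tame, and by Lemma~\ref{l:edge} so is its flow on each box $K$. We let $K$ and the function $t^*$ move with this flow. On $K^{(3)}$ we have $t^*=T'+1$, so there the flow is affine at all times. Put
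\[
\e_i=\e(B)^{3^{i-1}},\qquad1\leq i\leq I+1,
\]
so that $\e_{I+1}=\e(B')$. For each $i\leq I$ we insert in $K$ a pulse with $\e=\e_i$ centered at time $t_i$.

Shift $t$ and $t^*$ so that $t_i=0$, and move the origin with the center of $K$. Up to the stopping time we are then in the setting of Section~\ref{s:pulse}, with $S'$ and $\ell'$ in place of $S$ and $\ell$. In label coordinates $K$ is the product of a parallelogram, its \emph{section}, and an interval. The function $t^*$ depends only on $a_3$.

Take $A=1$ on the section of $K^{(4)}$ and $A=e^{-\ell'^2}$ outside the section of $K^{(3)}$. Let $U$ be given by Lemma~\ref{l:tune}. We cut off its stream function inside the section of $K$, without changing it on the section of $K^{(1)}$. Let $\chi_0$ be a smooth step, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We multiply both $U$ and the initial value of $W_0$ by $\chi_0(t^*-2)$. Then we run the recursion on the background $v_2$, from time $-\ell'$ to the end of the time interval.

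We claim that on the section of $K^{(2)}$
\begin{equation}\label{weight}
W_j\preceq A\,P\big(\min(t,t^*)\big)\qquad\text{as long as }\min(t,t^*)\leq\ell'.
\end{equation}
Consider first the times $t\leq t^*$. If $t^*\leq4$, then \eqref{green} holds with the weight $AP$, and Lemma~\ref{l:prop}(a) applies. If $t^*>4$, then by locality the coefficients coincide with those of Lemma~\ref{l:tune}. For $t\geq t^*$ the weight in \eqref{weight} is constant, and the claim follows from Lemmas~\ref{l:edge} and~\ref{l:prop}(a).

We now truncate, with the cutoff
\[
\kappa=\kappa_0(a_1,a_2)\,\chi_0(t+\ell'-1)\,\big[1-\chi_0(t-\ell'+2)\,\chi_0(t^*-\ell'+2)\big].
\]
Here $\kappa_0$ is transported by $v_2$, supported in the section of $K^{(2)}$, and equal to $1$ on the section of $K^{(3)}$. On the support of $\kappa$ the bound \eqref{weight} is available, and on the support of $\n_{x,t}\kappa$ its weight is at most $e^{-L^{12}/3}\leq\e^J$. By Lemma~\ref{l:trunc}, the pulse costs a force of size $\lambda^C\e_i$ in $C^k$.

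For $t\geq\ell'$ what is left of the pulse is supported where $t^*\leq\ell'$. This set does not meet $K^{(3)}$ or the supports of the later pulses. So the pulses do not interact, and between them the velocity on $K^{(3)}$ is exactly the affine field $v_2$.

We accompany each pulse by two small divergence-free perturbations supported in $K^{(3)}$. The first acts for $-\ell'-1<t<-\ell'$. It applies to the labels in $K^{(4)}$ a matrix $\Lambda\in SL_3(\R)$ with $|\Lambda-\mathrm{Id}|\leq C\e^{0.1}$, to be chosen below. The second acts for $\ell'<t<\ell'+1$. It undoes the map $Z_{\ell'}$ on $K^{(4)}$ by running $U$ backwards in label coordinates. Both are $\preceq\e^{0.1}$, and hence so are their forces.

Let $v'$ be the resulting field. In view of \eqref{hier}, the forces of Sections~\ref{s:one}--\ref{s:three} satisfy (a), and in the old unit of time $|v'-v|\leq B^C\mu$. Let $t_0=\tau t_{I+1}$, and put
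\[
K_i=K^{(2i+4)},\qquad Q'=K_{I+1}.
\]
The distortion of these parallelepipeds and the derivatives of their centers are bounded by $\lambda^C\leq B'$. They fill all but a fraction $CI/B\leq B^{-1/2}$ of $Q$. This proves (b).

\subsection{Mixing}\label{s:four}
A linear volume preserving change of variables with matrix bounded by $\lambda^C$ does not change the $L^2$ norm of a remainder. It changes the two bounds in \eqref{mixed} by a factor $\lambda^C$. Suppose that, just before the $i$-th pulse and in its label coordinates, $\theta$ is $\e$-mixed on $K_i$ up to such a factor, with $\e=\e_i$ and remainder $r$. For $i=1$ this follows from the hypothesis of the lemma.

Let $\chi$ be a cutoff supported in $K_i$ and equal to $1$ on $K^{(2i+5)}$. For $d\in\R^3$ let
\[
\mathcal M_dF=\langle F(\cdot-d\cos s)\rangle .
\]
This operator has the Fourier symbol $J_0(d\cdot\varsigma)$, where $\varsigma$ is the frequency and $J_0$ is the Bessel function. We will use only that
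\begin{equation}\label{bessel}
|J_0(y)|\leq1,\qquad |J_0(y)|^2\leq C(1+|y|)^{-1/2}.
\end{equation}
Since $\chi\theta=\dv(\chi G)+\chi r-G\cdot\n\chi$, the part of $\chi\theta$ with frequencies $|\varsigma|\leq\e^{-3.2}$ has norm at most $\|r\|_{L^2(K_i)}+\lambda^C\e^{0.1}|K|^{1/2}$. For $|\varsigma|>\e^{-3.2}$, the average of $|J_0(d\cdot\varsigma)|^2$ over $d$ in any ball of radius $\e^{3.1}$ is at most $C\e^{0.05}$. Therefore every such ball contains a point $d$ with
\begin{equation}\label{avg}
\|\mathcal M_d(\chi\theta)\|_2\leq\|r\|_{L^2(K_i)}+\e^{0.02}|K|^{1/2}.
\end{equation}
We take the ball centered at $\e^3\Xi$. As $|\Xi|\geq1$, there is $\Lambda\in SL_3(\R)$ with $|\Lambda-\mathrm{Id}|\leq C\e^{0.1}$ and $\Lambda d=\e^3\Xi$. This is the matrix used in Section~\ref{s:three}.

After the pulse and its two companions, the scalar on $K_{i+1}$ is $\theta^+=\theta\circ\Lambda^{-1}\circ\Psi^{-1}$. Put $F(a,s)=\theta(\Lambda^{-1}a-d\cos s)$. By Lemma~\ref{l:net} and the bound on $\n\theta$,
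\[
|\theta^+(a)-F(a,\e^{-10}a_3)|\leq\lambda^C\e^{0.3},\qquad|\n\theta^+|\leq\lambda^C\e^{-10.7}.
\]
Let
\[
G^+=\e^{10}\big[\partial_s^{-1}(F-\langle F\rangle)\big](a,\e^{-10}a_3)\;(0,0,1).
\]
Then $|G^+|\leq C\e^{10}$, and $\dv G^+$ differs from $F-\langle F\rangle$ by at most $\lambda^C\e^{6.3}$. On $K_{i+1}$ we have $\langle F\rangle=\mathcal M_d(\chi\theta)\circ\Lambda^{-1}$. So $\theta^+=\dv G^++r^+$, and by \eqref{avg}
\[
\|r^+\|_{L^2(K_{i+1})}\leq\|r\|_{L^2(K_i)}+2\e^{0.02}|K|^{1/2}.
\]
Since $\e_{i+1}^{3.3}=\e^{9.9}$ and $\e_{i+1}^{-3.7}=\e^{-11.1}$, the function $\theta^+$ is $\e_{i+1}$-mixed on $K_{i+1}$, with room to absorb any factor $\lambda^C$.

After $I$ pulses the scalar is $\e(B')$-mixed on $Q'$ at the initial time of this cell. We sum over the boxes by Minkowski's inequality and use $2I\e_1^{0.02}\leq1/B$. This gives (c), and the proof of Lemma~\ref{l:step} is complete. \qed

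\section{Application to the Navier-Stokes system}\label{s:NSE}

We now add viscosity:
\begin{equation}\label{nse}
\begin{split}
u_t+u\cdot\n u+\n p&=\nu\Delta u+f^\nu,\\
\n\cdot u&=0.
\end{split}
\end{equation}
In \cite{bd} anomalous dissipation is obtained for $N=3$, with a fixed smooth initial condition and forces converging in $C^\alpha$, $\alpha<1$. With one more dimension the forces can be made to converge in $C^\infty$.

\begin{corollary}
Let $u_0$, $f$, $T$ be as constructed in Theorem~\ref{t:main}. Along a sequence $\nu\to0$ there are smooth forces $f^\nu\to f$ in $C^\infty(\T^N\times[0,T])$ such that the solutions $u^\nu$ of \eqref{nse} with initial condition $u_0$ are smooth on $[0,T]$, and
\[
2\nu\int_0^T\|\n u^\nu\|_2^2\,dt\geq1-\delta^2 .
\]
\end{corollary}

\begin{proof}
Fix $k$. It suffices to find, for arbitrarily small $\nu$, a three-dimensional solution $v^\nu$ of \eqref{nse} whose force tends to $f$ in $C^k$, and for which the solution of
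\[
\theta^\nu_t+v^\nu\cdot\n\theta^\nu=\nu\Delta\theta^\nu,\qquad\theta^\nu(0)=\theta_0,
\]
satisfies \eqref{final} up to $o(1)$ at some time before $T$. The energy equality for $\theta^\nu$ and a diagonal choice in $k$ then give the claim.

We stop the cascade at $v^j$, and let $B=B_j$ and $\e=\e(B)$, with $j\to\infty$. No frequency used so far exceeds $\e^{-10/3}$, so $\|v^j\|_{C^{k+2}}\leq\e^{-C}$. A pulse with parameter $\e_i$ has a flow with gradient at most $\e_i^{-10}$ at all times, by the proof of Lemma~\ref{l:net}. Multiplying these bounds, we see that the flow of $v^j$ has gradient at most $\e^{-C}$ along the trajectories that enter the cells of generation $j$. Here $C$ does not depend on $j$. Fix $n$ much larger than these constants, and let $\lambda=\e^{-n}$. We choose the viscosity equal to $\nu=\e^{2n+1}$ in the time unit of generation $j$. In the original unit it is at most $B\nu$, so the viscous term for $v^j$ tends to zero in $C^k$ and can be put in the force.

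In each cell $Q$ we first apply to the labels in $Q^{(1)}$ a matrix $\Lambda$ as in Section~\ref{s:three}, during $-\ell<t<-\ell+1$. We then repeat Section~\ref{s:one} with the present $\e$ and $n$. Viscosity adds the term $\e(e_3\partial_s+\e^n\n)^2W$ to the right hand side of \eqref{w2}. It involves only earlier coefficients, so Lemmas~\ref{l:prop}(a) and~\ref{l:trunc} remain valid. On $Q^{(1)}$ the coefficient $W_i$ is now a multiple of $\Theta^{(2i)}$, and for $i\geq1$ it vanishes on the teeth. This defines $v^\nu$, and its force tends to $f$ in $C^k$.

Let $\chi$ be a cutoff which at time $-\ell$ is supported in the sets $Q^{(2)}$ and equals $1$ on the sets $Q^{(3)}$. Let $\chi$ and the inviscid scalar $\theta$ be transported by $v^\nu$. Since both scalars are bounded by $1$,
\[
\frac d{dt}\int\chi^2(\theta^\nu-\theta)^2\leq C\nu\int\big(\chi^2|\n\theta|^2+|\n\chi|^2\big).
\]
Up to time $-\ell+1$ the last integral is at most $\e^{-C}$, with $C$ independent of $n$. Hence $\chi(\theta^\nu-\theta)\to0$ in $L^2$ at that time. The same inequality, with a fixed transported cutoff, shows that $\theta^\nu\to0$ outside $Q_0$.

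On a tooth inside $Q^{(1)}$, the position of a particle at time $-\ell+1$ has the label
\[
z=a+\e^2\Theta(\lambda a_3)\int_{-\ell}^t\kappa\dot\eta\,dt' .
\]
This is an affine function of $x$, and its gradient is the same on all teeth of $Q$. In the variables $z$ the scalar solves a heat equation whose coefficients depend only on time. The associated diffusion, run backwards from time $0$ to time $-\ell+1$, is Gaussian until it leaves the tooth. Its increments are of size at most $B^C\e^{5/2}$, and those of $z_3$ are of size at most $B\e^{1/2}/\lambda$. If it starts in $Q^{(4)}$, at distance at least $1/(B\lambda)$ from the sides of its tooth, then with probability $1-o(1)$ it stays in the tooth and ends where $\chi=1$. So, on all but a fraction $C/B$ of $Q$,
\[
\theta^\nu(z,0)=\mathcal G*\big((\chi\theta)|_{t=-\ell}\circ\Lambda^{-1}\big)(z)+\text{error},
\]
and the errors, taken over all cells together, tend to zero in $L^2$. Here $\mathcal G$ is a Gaussian with
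\[
\hat{\mathcal G}(\varsigma)\leq e^{-(d_0\cdot\varsigma)^2},\qquad d_0=\sqrt\nu\int_{-1}^0\partial_{x_3}z\,dt .
\]
By \eqref{eta}, $|d_0|\geq\frac12\e^{5/2}$. The function $e^{-y^2}$ satisfies \eqref{bessel}, and $d=\Lambda^{-1}d_0$ can be any point of the ball of radius $\e^{3.1}$ around $d_0$. So the argument that gave \eqref{avg} provides a $\Lambda$ for which the convolution has norm at most $\|r\|_{L^2(Q)}+\e^{0.02}|Q|^{1/2}$. Summing over the cells, we obtain \eqref{final} for $\theta^\nu$, up to $o(1)$, at the time $0$ of generation $j$. This time precedes $T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acm}
G.~Alberti, G.~Crippa, and A.~L. Mazzucato.
\newblock Exponential self-similar mixing by incompressible flows.
\newblock {\em J. Amer. Math. Soc.}, 32:445--490, 2019.

\bibitem{ab}
L.~Alp\"oge and T.~Buckmaster.
\newblock Preprints on blow-up with smooth forcing for the Boussinesq and Euler equations, September 2026.
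\newblock Summarized in \cite[Section 1.4]{abc}.

\bibitem{abc}
L.~Alp\"oge, T.~Buckmaster, and M.~P. Coiculescu.
\newblock Finite-time singularity formation for the three-dimensional Euler equations.
\newblock arXiv:2611.26772.

\bibitem{bd}
E.~Bru\`e and C.~De~Lellis.
\newblock Anomalous dissipation for the forced 3D Navier-Stokes equations.
\newblock {\em Comm. Math. Phys.}, 400:1507--1533, 2023.

\bibitem{cw}
D.~Chae and J.~Wolf.
\newblock Energy concentrations and Type I blow-up for the 3D Euler equations.
\newblock {\em Comm. Math. Phys.}, 376:1627--1669, 2020.

\bibitem{cp}
A.~Cheskidov and Q.~Peng.
\newblock Anomalous dissipation at Onsager-critical regularity.
\newblock arXiv:2512.24568.

\bibitem{cm}
D.~C\'ordoba and L.~Mart\'inez-Zoroa.
\newblock Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force.
\newblock arXiv:2309.08495.

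\bibitem{cm2}
D.~C\'ordoba and L.~Mart\'inez-Zoroa.
\newblock Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source.
\newblock arXiv:2410.22920.

\bibitem{cc}
A.~D.~D. Craik and W.~O. Criminale.
\newblock Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier-Stokes equations.
\newblock {\em Proc. Roy. Soc. London Ser. A}, 406:13--26, 1986.

\bibitem{e}
T.~M. Elgindi.
\newblock Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$.
\newblock {\em Ann. of Math.}, 194:647--727, 2021.

\bibitem{fv}
S.~Friedlander and M.~M. Vishik.
\newblock Instability criteria for the flow of an inviscid incompressible fluid.
\newblock {\em Phys. Rev. Lett.}, 66:2204--2206, 1991.

\bibitem{js}
C.~J.~P. Johansson and M.~Sorella.
\newblock Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field.
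\newblock arXiv:2409.03599.

\bibitem{ls}
T.~M. Leslie and R.~Shvydkoy.
\newblock The energy measure for the Euler and Navier-Stokes equations.
\newblock {\em Arch. Ration. Mech. Anal.}, 230:459--492, 2018.

\bibitem{li}
C.~Li.
\newblock An annular spiral construction for anomalous dissipation in the forced Navier-Stokes equations.
\newblock arXiv:2611.29458.

\bibitem{lh}
A.~Lifschitz and E.~Hameiri.
\newblock Local stability conditions in fluid dynamics.
\newblock {\em Phys. Fluids A}, 3:2644--2651, 1991.

\bibitem{o1}
OpenAI.
\newblock Finite time blowup for the Euler equation.
\newblock Preprint, 2026.

\bibitem{o2}
OpenAI.
\newblock Preprint on finite time blowup for the Navier-Stokes equations with smooth forcing, September 2026.

\bibitem{s}
R.~Shvydkoy.
\newblock A study of energy concentration and drain in incompressible fluids.
\newblock {\em Nonlinearity}, 26:425--436, 2013.

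\bibitem{z}
F.~Zheng.
\newblock Finite-time blowup of the Euler equation without forcing.
\newblock arXiv:2610.02509.

\end{thebibliography}
\end{document}
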